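# The Altshuler–Shklovskii formula for Gaussian band matrices down to the localization scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the covariance of resolvent traces, and prove a central limit theorem, for real symmetric Gaussian matrices with a general stochastic variance profile. The error is controlled by the Green function of the associated Markov chain. For band matrices in dimensions one and two, this proves the Altshuler–Shklovskii formula on the whole conjectured range of scales, up to logarithms, including its crossover to Wigner–Dyson statistics. In dimension one the range is $\eta\gg\max(W^{-2},N^{-1})$, compared with the previously known $\eta\gg W^{-1/3}$. The proof does not use any earlier local law.

## 1. Introduction

Let $G(z)=(H-z)^{-1}$. Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $z=-m-1/m$, $|m|<1$ and $m'=m^2/(1-m^2)$. Covariances are taken without complex conjugation, and $\operatorname{Var}X=\mathbb E|X-\mathbb EX|^2$.

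### 1.1 Previous results

Khorunzhy and Kirsch [KK] studied real Gaussian $N\times N$ matrices with variance profile $W^{-1}u((x-y)/W)$. For $W\asymp N^\chi$ with $1/3<\chi<1$, and $|\operatorname{Im}z|,|\operatorname{Im}w|\ge3$, they proved
$$\operatorname{Cov}(\operatorname{Tr}G(z),\operatorname{Tr}G(w))=\frac NW\left(\frac{m'(z)m'(w)}{\pi}\int\frac{\hat u(p)\,dp}{(1-m(z)m(w)\hat u(p))^2}+o(1)\right).\tag{1}$$
If $1-\hat u(p)\sim c|p|^\nu$, the limiting expression has a singularity $|z-w|^{1/\nu-2}$ on the real axis, in agreement with the prediction of Altshuler and Shklovskii [AS]. That the actual covariance behaves this way was left as a heuristic.

Macroscopic central limit theorems were later proved in [AZ, LS, Sh]. On mesoscopic scales $\eta\to0$, the best result I know is that of Erdős and Knowles [EK]; see also [Lo]. They prove the Altshuler–Shklovskii formulas and Gaussian fluctuations in dimension $d$ for $\eta=W^{-d\rho}$ with $\rho<1/3$. They point out that the full range in $d=1$ should be $\eta\gg W^{-2}$.

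More recent work gives optimal local laws and delocalization [YY, ER, DYYY, FYY, LY], and microscopic statistics [YY, ER, FZ, GR]. To my knowledge it does not determine the mesoscopic covariance.

### 1.2 Results

Fix $\gamma\in(0,1)$. Let $S$ be a symmetric $N\times N$ matrix with nonnegative entries, row sums $1$, and spectrum in $[-1+\gamma,1]$. Let $H$ be real symmetric, with independent centered Gaussian entries $H_{xy}$, $x\le y$, of variance $(1+\delta_{xy})S_{xy}$. For $0<\eta\le1$ put
$$B=B(\eta)=\max_{x,y}\Big(\frac S{1+\eta-S}\Big)_{xy},\qquad \mathbb D=\mathbb D(\eta,\gamma)=\{z:|\operatorname{Im}z|\ge\eta,\ |\operatorname{Im}m(z)|\ge\gamma\},$$
$$\mathcal C(z,w)=2m'(z)m'(w)\operatorname{Tr}\frac S{(1-m(z)m(w)S)^2},\qquad \mathcal E=\mathcal E(\eta)=(\log N)^{50}\,\frac{NB^{3/2}}\eta .$$

**Theorem 1.** *Let $N\ge N_0(\gamma)$ and $B\le(\log N)^{-100}$.*

*(a) For all $z,w\in\mathbb D$,*
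$$|\operatorname{Cov}(\operatorname{Tr}G(z),\operatorname{Tr}G(w))-\mathcal C(z,w)|\le\mathcal E.$$

*(b) Let $\mu$ be a complex measure on $\mathbb D$, with total variation $\|\mu\|$, such that $X=\int\operatorname{Tr}G\,d\mu$ is real and $\sigma^2:=\iint\mathcal C\,d\mu\,d\mu>0$. Then $(X-\mathbb EX)/\sigma$ is within total variation distance $2\|\mu\|^2\mathcal E/\sigma^2$ of a standard Gaussian.*

*(c) For each $z\in\mathbb D$, with probability at least $1-e^{-c(\log N)^4}$,*
$$\max_{x,y}|G_{xy}(z)-m(z)\delta_{xy}|\le(\log N)^8\sqrt B.$$

For a band profile, $\mathcal C$ is a Riemann sum for the main term of (1).

We now specialize to band matrices. Let $u\ge0$ be a bounded, radial, radially nonincreasing probability density on $\mathbb R^d$. Assume one of the following:

- $\int|x|^2u<\infty$, in which case we put $\nu=2$;
- $u(x)\sim c|x|^{-d-\nu}$ at infinity, with $c>0$ and $0<\nu<2$.

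Then $1-\hat u(p)\sim c_u|p|^\nu$ as $p\to0$, for some $c_u>0$. On the torus $(\mathbb Z/\ell\mathbb Z)^d$, with $N=\ell^d$ and $W\le\ell$, take
$$S_{xy}=Z_W^{-1}\sum_{n\in\mathbb Z^d}u\Big(\frac{x-y+n\ell}W\Big),\qquad Z_W=\sum_{x\in\mathbb Z^d}u(x/W).$$
Fix $E\in(-2,2)$ and put $\alpha=d/\nu$. Define the Thouless energy $E_c=c_u\sqrt{4-E^2}\,(2\pi W/\ell)^\nu$ and
$$g(\eta)=\min(N\eta,\,W^d\eta^{1-\alpha}),\qquad \mathcal V(\eta)=\frac N{\eta\, g(\eta)},\qquad \Upsilon=g(\eta)^{-1/2}+g(\eta)W^{-3d/2},$$
$$\mathcal A(\omega)=2\sum_{n\in\mathbb Z^d}\frac1{(E_c|n|^\nu-i\omega)^2}\qquad(\operatorname{Im}\omega>0).$$

**Theorem 2.** *Let $\alpha<2$. Suppose that $N\to\infty$, $\eta\to0$ and $\Upsilon\le(\log N)^{-55}$.*

*(a) If $z,w\to E$ with $\operatorname{Im}z\ge\eta$ and $\operatorname{Im}w\le-\eta$, then*
$$\operatorname{Cov}(\operatorname{Tr}G(z),\operatorname{Tr}G(w))=\mathcal A(z-w)+o\big(\mathcal V(|z-w|)\big)+O\big((\log N)^{52}\,\Upsilon\,\mathcal V(\eta)\big).$$

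*(b) We have $\operatorname{Var}\operatorname{Tr}G(E+i\eta)\sim\mathcal A(2i\eta)\asymp\mathcal V(\eta)$. The standardized trace converges in law to a standard complex Gaussian.*

*(c) Suppose $\Upsilon\le N^{-c}$ for a fixed $c>0$, and let $0\ne f\in C_c^\infty(\mathbb R;\mathbb R)$. Then $\operatorname{Tr}f((H-E)/\eta)$ is asymptotically Gaussian, with variance*
$$\frac{1+o(1)}{\pi^2}\int_0^\infty t\,|\hat f(t)|^2\sum_{n\in\mathbb Z^d}e^{-tE_c|n|^\nu/\eta}\,dt,\qquad\hat f(t)=\int f(x)e^{itx}dx.$$

For $|\omega|\ll E_c$ we have $\mathcal A(\omega)\sim-2/\omega^2$, the Wigner–Dyson law. For $|\omega|\gg E_c$ the sum becomes an integral. With $v_d$ the volume of the unit ball,
$$\mathcal A(\omega)\sim2v_d\,\Gamma(1+\alpha)\Gamma(2-\alpha)\,E_c^{-\alpha}(-i\omega)^{\alpha-2}.$$
For $d=1$ this is the power law of [KK], now proved for the actual covariance.

If $\alpha\le1$, then $\Upsilon\le2g^{-1/2}$, so the only condition is $g\ge(\log N)^C$. Up to the logarithm this is the conjectured range, since at $g\asymp1$ the variance $N/(\eta g)$ reaches the Poisson order $N/\eta$. The following table gives the ranges, omitting powers of $\log N$ and assuming $W\ge(\log N)^C$.

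| Profile | Range in Theorem 2 | Range in [EK] |
|---|---|---|
| $d=1,\ \nu=2$ | $\eta\gg\max(W^{-2},N^{-1})$ | $\eta\gg W^{-1/3}$ |
| $d=1,\ 1<\nu<2$ | $\eta\gg\max(W^{-\nu/(\nu-1)},N^{-1})$ | — |
| $d=2,\ \nu=2$ | $\eta\gg N^{-1}$ | $\eta\gg W^{-2/3}$ |
| $d=3,\ \nu=2$ | $\eta\gg W^{-3}$; all $\eta\gg N^{-1}$ if $\ell\ll W^{5/2}$ | $\eta\gg W^{-1}$ |

There are three limitations. The range in $d=3$ is not complete. We treat only real Gaussian entries, as in [KK]. Finally, [EK] allows arbitrary mesoscopic separations $|z-w|\gg\eta$, whereas our error is negligible for $|z-w|\le\eta\,\Upsilon^{-1/2}(\log N)^{-27}$. The free boundary condition of [KK] is discussed in §6.3.

As a by-product, Theorem 1(c) and (22) below show that for every $d\ge2$ and $W\ge(\log N)^C$, all bulk eigenvectors satisfy $\|\psi\|_\infty^2\le(\log N)^C/N$ with high probability. For a complex block model in $d=2$ this is due to Lai and Yang [LY], with a much better exponent. They propose $d\ge3$ as future work.

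### 1.3 Method

We use the characteristic flow [SW], applied to band matrices in [DY, YY]. Removing the part of a two-resolvent quantity that Ward's identity determines comes from [YY], with two-sided versions in [ER, LY]. Flows of $T$-variables appear in [FYY]. Operator norms of resolvent blocks and matrix martingales appear in [LY].

The new step is to regard $|G_{xy}|^2$ as random conductances and to compare their Dirichlet form with a deterministic one, uniformly over all test vectors. In the right norm the linearized flow is bounded, so no spatial decay estimates are needed. An argument in the style of Nash then gives pointwise bounds.

The covariance follows from a weighted version of the Berezin–Pastur moment hierarchy described in [KK]. Gaussianity follows from Stein's method combined with Gaussian integration by parts [NP].

## 2. Preliminaries

In §§2–5, implicit constants depend only on $\gamma$, and $N$ is large. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, and $\|\cdot\|_{\max}$ for the largest absolute entry. The entrywise product is $\circ$. A vector appearing in a commutator or between matrices is read as a diagonal matrix. Put $s_x=\operatorname{diag}(\sqrt{S_{xy}})_y$.

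The Neumann series, the row sums, and the resolvent identity give, respectively,
$$S_{xy}\le2B,\qquad B\ge\frac1{N\eta},\qquad B(\eta')\le\frac\eta{\eta'}B(\eta)\quad(\eta'\le\eta).\tag{2}$$
Set
$$\varphi=(\log N)^2,\qquad\Lambda=\varphi^4\sqrt B,\qquad\epsilon=\varphi^2\Lambda .$$
In §§2–4 we assume only $B\le\varphi^{-40}$. Then
$$\eta\ge 1/N,\qquad N^{-1/2}\le\Lambda\le\varphi^{-16},\qquad \epsilon^2\le\Lambda,\qquad\epsilon\Lambda\le\sqrt B,\qquad\varphi^6\Lambda^3\le B.$$
An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\varphi^2}$. This property survives intersecting polynomially many events.

For $z\in\mathbb D$ we have $|m|^{-2}-1=\operatorname{Im}z/\operatorname{Im}m\ge\eta$.

**Lemma 3** (cf. [EKYY]). *If $z,w\in\mathbb D$ lie in the same half-plane, $t\in[0,1]$ and $\zeta=t\,m(z)m(w)$, then $\|(1-\zeta S)^{-1}\|\lesssim1$ and $\|(1-\zeta S)^{-1}\|_{\infty\to\infty}\lesssim\varphi$.*

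*Proof.* The argument of $m(z)m(w)$ lies in $[2\gamma,2\pi-2\gamma]$. Hence $|1-\zeta\lambda|\gtrsim1$ for $\lambda\in[-1+\gamma,1]$, which is the first claim. It follows that $J=(1+\zeta S)/2$ satisfies $\|J\|\le1-c$. Also $\|J\|_{\infty\to\infty}\le1$. Now use $(1-\zeta S)^{-1}=\frac12\sum_n J^n$ and $\|J^n\|_{\infty\to\infty}\le\min(1,\sqrt N(1-c)^n)$. ∎

**Lemma 4** (cf. [Tr]). *Let $Y_t=\sum_e\int_0^tY_e(s)\,d\beta_e(s)$, where the $\beta_e$ are independent real Brownian motions and the $Y_e$ are bounded adapted matrices of size at most $N$. Call*
$$v=\max\Big(\Big\|\sum_e Y_eY_e^*\Big\|,\Big\|\sum_e Y_e^*Y_e\Big\|\Big)$$
*the variance rate. If $\int_0^1v\le\sigma^2$ almost surely, then $\sup_{t\le1}\|Y_t\|\le\varphi\sigma$ w.o.p.*

*Proof.* Let $\hat Y$ be the Hermitian dilation of $Y$. For Hermitian $P,Q$ we have $\partial_s^2\operatorname{Tr}e^{P+sQ}|_{s=0}\le\operatorname{Tr}Q^2e^P$, because $\frac{e^a-e^b}{a-b}\le\frac{e^a+e^b}2$. By Itô's formula, $\exp(-\frac{\lambda^2}2\int_0^tv)\operatorname{Tr}e^{\lambda\hat Y_t}$ is a positive supermartingale. Taking $\lambda=\varphi/\sigma$ bounds the failure probability by $2Ne^{-\varphi^2/2}$. ∎

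We also use Schur's formulas. Let $H$ have profile $tS$ with $t\le1$. Let $\xi$ be its $a$-th column with the diagonal entry set to zero. Let $G^{(a)}$ be the resolvent of the minor, extended by zeros. Then
$$G^{(a)}=G-\frac{Ge_ae_a^TG}{G_{aa}},\qquad G_{ab}=-G_{aa}\,\xi^TG^{(a)}e_b\ \ (b\ne a),\qquad\frac1{G_{aa}}=H_{aa}-z-\xi^TG^{(a)}\xi.\tag{3}$$
Suppose a vector $v$ and a matrix $Q$ depend only on the minor and are supported off the index $a$. The Gaussian tail bound and the Hanson–Wright inequality give, w.o.p.,
$$|\xi^Tv|\le\varphi\|s_av\|,\qquad|\xi^TQ\xi-t\operatorname{Tr}s_aQs_a|\le\varphi^2\|s_aQs_a\|_{\rm HS}.\tag{4}$$

## 3. The local law

### 3.1 The flow

Take independent Brownian motions $\beta_{xy}$, indexed by ordered pairs, and put
$$H_t=\sum_{x,y}\sqrt{S_{xy}/2}\,(e_xe_y^T+e_ye_x^T)\,\beta_{xy}(t),\qquad0\le t\le1.$$
Then $H_1$ has the law of $H$. Moreover $dH\,Q\,dH=\mathcal S[Q]\,dt$, where
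$$\mathcal S[Q]_{ab}=\delta_{ab}\sum_xS_{ax}Q_{xx}+S_{ab}Q_{ba},\qquad\|\mathcal S[Q]\|\le2\|Q\|_{\max}.$$
For $z\in\mathbb D$ and $m=m(z)$ put
$$z_t=-1/m-tm,\qquad G_t=(H_t-z_t)^{-1},\qquad\kappa_t=(1+\eta-t)^{-1}.$$
Then $G_0=m$, $z_1=z$ and $|\operatorname{Im}z_t|\ge\gamma/\kappa_t$. We will often use
$$\int_0^1\kappa_s\,ds\le\varphi,\qquad \int_0^t\kappa_s^{3/2}ds\le2\sqrt{\kappa_t}.$$
Time subscripts are dropped when no confusion can arise. Itô's formula gives
$$dG=-G\,dH\,G+GVG\,dt,\qquad V=\mathcal S[G]-m.\tag{5}$$

Fix $z,w\in\mathbb D$ in **opposite** half-planes, and mark quantities belonging to $w$ by a tilde. The symmetric matrix $L=G\circ\tilde G$ satisfies
$$dL=(LSL+\Xi+F)\,dt+dM,\tag{6}$$
where
$$\Xi_{ab}=\sum_{x,y}S_{xy}G_{ax}\tilde G_{ay}G_{yb}\tilde G_{xb},\qquad F=(GVG)\circ\tilde G+G\circ(\tilde G\tilde V\tilde G),$$
$$dM=-(G\,dH\,G)\circ\tilde G-G\circ(\tilde G\,dH\,\tilde G).$$
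Its deterministic counterpart is $K_t=((m\tilde m)^{-1}-tS)^{-1}$. It satisfies $\dot K=KSK$, $K_0=L_0$ and $K_t\mathbf1=k_t\mathbf1$, where
$$k_t=\frac1{(m\tilde m)^{-1}-t}=\frac{m-\tilde m}{z_t-\tilde z_t},\qquad |k_t|\le\kappa_t .$$
Put $R=L-K$, $T=SL$ and $\Theta=SK$. By the Neumann series, $\|\Theta_t\|_{\max}\le B$, and the absolute row and column sums of $\Theta_t$ are at most $\kappa_t$.

### 3.2 The Dirichlet norm

For a symmetric matrix $Q$ define $Q^\flat=\operatorname{diag}(Q\mathbf1)-Q$, so that
$$f^TQ^\flat h=\tfrac12\sum_{a,b}Q_{ab}(f_a-f_b)(h_a-h_b).$$
Let $\mathcal D(f)=\sum_{x,y} S_{xy}|f_x-f_y|^2=2f^*(1-S)f$. Define
$$A_t=\kappa_t\frac{1+\eta-S}{1+\eta-tS},\qquad\|f\|_t^2=f^*A_tf,\qquad\|Q\|_{(t)}=\|A_t^{-1/2}QA_t^{-1/2}\|=\sup_{\|f\|_t,\|h\|_t\le1}|f^TQh|,$$
and put $U_{s,t}=K_tK_s^{-1}=1+(t-s)SK_t$.

**Lemma 5.**

1. *$\|f\|_t^2\le2\kappa_t\|f\|^2$ and $\kappa_t\mathcal D(f)\lesssim\|f\|_t^2$.*
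2. *$\|U_{s,t}f\|_s\lesssim\|f\|_t$ for $s\le t$.*
3. *Every $f$ with $\|f\|_t\le1$ splits as $f=f^{\rm s}+f^{\rm r}$, where*
$$\|f^{\rm s}\|_t\le1,\qquad\mathcal D(f^{\rm s})\lesssim\kappa_t^{-2},\qquad\|f^{\rm s}\|_\infty\le\sqrt B/\kappa_t,\qquad\|f^{\rm r}\|^2\lesssim1/\kappa_t.$$

*Proof.* For an eigenvalue $\lambda$ of $S$ put $p=1+\eta-\lambda$ and $q_t=1+\eta-t\lambda$. The corresponding eigenvalue of $A_t$ is $\kappa_tp/q_t$. We have $1-\lambda\le p\le2q_t$ and $1/\kappa_t\le q_t\le3$. This gives part 1.

If $\lambda\ge0$, then $|U_{s,t}(\lambda)|\le1+(t-s)\lambda/q_t=q_s/q_t\le\kappa_t/\kappa_s$. Therefore
$$|U_{s,t}|^2A_s/A_t\le\frac{\kappa_sq_s}{\kappa_tq_t}\le1.$$
If $\lambda<0$, then $|U_{s,t}|\le1+1/\gamma$ and $A_s\le2A_t$. This gives part 2.

For part 3 take $f^{\rm s}=\kappa_t^{-1}S(1+\eta-tS)^{-1}f$. The multipliers producing $f^{\rm s}$ and $f^{\rm r}$ are $\lambda/(\kappa_tq_t)$ and $(1+\eta)(1-\lambda)/q_t$. The first, second and fourth bounds follow from the inequalities for $p$ and $q_t$. Finally, by Cauchy–Schwarz,
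$$\kappa_t^2|f^{\rm s}_x|^2\le\big(S^2(1+\eta-tS)^{-2}A_t^{-1}\big)_{xx}\le\big(S^2(1+\eta-S)^{-1}\big)_{xx}\le B.\qquad∎$$

### 3.3 The bootstrap

**Proposition 6.** *W.o.p., for all $t\in[0,1]$,*
$$\text{(A)}\ \ \|G_t-m\|_{\max}\le\Lambda,\qquad\text{(B)}\ \ \max_{x,y}\|s_xG_ts_y\|\le\epsilon^2,\qquad\text{(C)}\ \ \|R_t^\flat\|_{(t)}\le\epsilon .$$

At $t=1$, (A) is Theorem 1(c).

*Proof.* Impose (A) and (B) for both $z$ and $w$, and hence for their conjugates. Impose (C) for the three pairs $(z,w)$, $(z,\bar z)$ and $(w,\bar w)$. All these inequalities are strict at $t=0$. Let $\tau$ be the first time one of them becomes an equality, with $\tau=1$ if there is no such time.

By continuity it suffices to show that w.o.p. all of them are strict at $\tau$. Below, all times are at most $\tau$, all martingales are stopped at $\tau$, and the estimates apply to each of the three pairs.

**Step 0: consequences of (A)–(C).** Ward's identity $G^*G=GG^*=\operatorname{Im}G/\operatorname{Im}z_t$, together with (A), (B) and (2), gives
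$$\|G\|\lesssim\kappa,\quad\|Ge_x\|\lesssim\sqrt\kappa,\quad\|s_xGe_y\|\lesssim\Lambda,\quad\|Gs_x\|\lesssim\epsilon\sqrt\kappa,\quad\|V\|\lesssim\Lambda.\tag{7}$$
In particular $\|T\|_{\max}\lesssim\Lambda^2$, and the absolute row and column sums of $L$ and $T$ are $O(\kappa)$.

Since $G\tilde G=(G-\tilde G)/(z_t-\tilde z_t)$ and $|z_t-\tilde z_t|\ge2\gamma/\kappa$,
$$\|G\tilde G-k_t\|_{\max}\lesssim\kappa\Lambda.\tag{8}$$
Write $R=r-R^\flat$, where $r=\operatorname{diag}(R\mathbf1)$ has entries $(G\tilde G)_{aa}-k_t$. By (8), (C) and Lemma 5(1),
$$\|r\|\lesssim\kappa\Lambda,\qquad\|R^\flat f\|\lesssim\epsilon\sqrt\kappa\,\|f\|_t,\qquad\|T-\Theta\|\le\|R\|\lesssim\epsilon\kappa.\tag{9}$$
For the pair $(z,\bar z)$ we have
$$0\le K^\flat=\frac{t(1-S)}{(|m|^{-2}-t)(|m|^{-2}-tS)}\le A_t,\qquad \|[f,G]\|_{\rm HS}^2=2f^*L^\flat f.$$
The same holds for $(w,\bar w)$. So (C) gives, for every vector $f$,
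$$\|[f,G]\|_{\rm HS}+\|[f,\tilde G]\|_{\rm HS}\lesssim\|f\|_t.\tag{10}$$

**Step 1: improving (B).** Apply (5) to $s_xGs_y$. Its initial norm is at most $2B$, and by (7) its drift has norm $O(\kappa\epsilon^2\Lambda)$. The variance rate is the norm of
$$s_xG\,\mathcal S[Gs_y^2G^*]\,G^*s_x,$$
or of the analogous matrix with $x$ and $y$ exchanged. Since $\|Gs_y^2G^*\|_{\max}\lesssim\Lambda^2$, this is $O(\kappa\epsilon^2\Lambda^2)$. By Lemma 4, w.o.p.
$$\|s_xG_ts_y\|\lesssim B+\varphi\epsilon^2\Lambda+\varphi^{3/2}\epsilon\Lambda=o(\epsilon^2).$$

**Step 2: the drift in (C).** Insert $L=(K-R^\flat)+r$ into (6). The symmetric matrix
$$(K-R^\flat)S(K-R^\flat)-KSK$$
annihilates $\mathbf1$, so $\flat$ only changes its sign. We obtain
$$dR^\flat=(KSR^\flat+R^\flat SK+J)\,dt+dM^\flat,\qquad J=-R^\flat SR^\flat+(rSL+LSr-rSr)^\flat+F^\flat+\Xi^\flat .$$
Differentiating $K^{-1}R^\flat K^{-1}$ gives
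$$R_t^\flat=\int_0^tU_{s,t}\,(J_s\,ds+dM_s^\flat)\,U_{s,t}.\tag{11}$$
We claim that $\|J_t\|_{(t)}\lesssim\kappa_t\Lambda$. Let $\|f\|_t,\|h\|_t\le1$ and consider the four terms of $J$.

*The quadratic term.* By (9), $|f^TR^\flat SR^\flat h|\lesssim\kappa\epsilon^2\le\kappa\Lambda$.

*The terms containing $r$.* Write $f_a-f_b=(f_a-f_x)+(f_x-f_b)$. Then
$$\sum_{a,x,b}S_{ax}|L_{xb}||f_a-f_b|^2\lesssim\kappa\mathcal D(f)+\|[f,G]\|_{\rm HS}\|[f,\tilde G]\|_{\rm HS}\lesssim1.$$
By Cauchy–Schwarz, $rSL+LSr$ contributes $O(\|r\|)=O(\kappa\Lambda)$. The term $rSr$ contributes at most $\|r\|^2\sqrt{\mathcal D(f)\mathcal D(h)}\lesssim\kappa\Lambda^2$.

*The term $F$.* We have
$$|f^T((GVG)\circ\tilde G)^\flat h|\le\|[f,GVG]\|_{\rm HS}\,\|[h,\tilde G]\|_{\rm HS},$$
and the last factor is $O(1)$. Split $f$ as in Lemma 5. By (7),
$$\|[f^{\rm r},GVG]\|_{\rm HS}\le2\|f^{\rm r}G\|_{\rm HS}\|V\|\|G\|\lesssim\kappa\Lambda.$$
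Since $V-S\circ G$ is diagonal,
$$[f^{\rm s},GVG]=[f^{\rm s},G]VG+G[f^{\rm s},S\circ G]G+GV[f^{\rm s},G].$$
Here $\|[f^{\rm s},S\circ G]\|_{\rm HS}^2\le\Lambda^2\mathcal D(f^{\rm s})\lesssim\Lambda^2/\kappa^2$. By (7) and (10), all three terms have Hilbert–Schmidt norm $O(\kappa\Lambda)$. The other half of $F$ is treated in the same way.

*The term $\Xi$.* Write $f_a-f_b=(f_a-f_x)+(f_x-f_b)$ and $h_a-h_b=(h_a-h_y)+(h_y-h_b)$. Then $2f^T\Xi^\flat h$ is the sum over $x,y$, with weight $S_{xy}$, of the following four terms, up to signs:
$$([f,G][h,\tilde G])_{xy}(\tilde GG)_{xy},\qquad(G\tilde G)_{xy}([f,\tilde G][h,G])_{xy},$$
$$([f,G]\tilde G)_{xy}(\tilde G[h,G])_{xy},\qquad(G[h,\tilde G])_{xy}([f,\tilde G]G)_{xy}.$$
By (8) and (2), the matrix $(S_{xy}|(G\tilde G)_{xy}|)$ has row and column sums $O(\kappa\Lambda)$. So the first two terms contribute $O(\kappa\Lambda)$, by Cauchy–Schwarz and (10). For any matrix $Q$, (7) gives
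$$\sum_{x,y}S_{xy}|(QG)_{xy}|^2=\sum_x\|e_x^TQGs_x\|^2\lesssim\kappa\epsilon^2\|Q\|_{\rm HS}^2.$$
The same bound holds for $GQ$, and with $\tilde G$ in place of $G$. So the last two terms contribute $O(\kappa\epsilon^2)$.

This proves the claim. By Lemma 5(2), the drift integral in (11) has $(t)$-norm $O(\varphi\Lambda)$.

**Step 3: the martingale in (C).** The coefficient of $d\beta_{xy}$ in $f^TdM^\flat h$ is $-\sqrt{S_{xy}/2}\,Z_{xy}(f,h)$, plus the same expression with $G$ and $\tilde G$ exchanged, where
$$Z(f,h)=G[f,[h,\tilde G]]G=G[h,[f,\tilde G]]G.$$
We claim that, for $\|f\|_t\le1$,
$$\sum_{x,y}S_{xy}\sup_{\|h\|_t\le1}|Z_{xy}(f,h)|^2\lesssim\kappa\Lambda^2.\tag{12}$$
Split $h=h^{\rm s}+h^{\rm r}$. Put $Q=[f,\tilde G]$. Since $\|h^{\rm r}\|^2\lesssim1/\kappa$, Cauchy–Schwarz gives
$$|Z_{xy}(f,h^{\rm r})|^2\lesssim\kappa^{-1}\sum_c\big(|G_{xc}|^2|(QG)_{cy}|^2+|(GQ)_{xc}|^2|G_{cy}|^2\big).$$
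The right side does not depend on $h$. Its sum against $S_{xy}$ is at most
$$C\kappa^{-1}\Lambda^2\big(\|QG\|_{\rm HS}^2+\|GQ\|_{\rm HS}^2\big)\lesssim\kappa\Lambda^2 .$$
Next put $Y=[h^{\rm s},\tilde G]$, so that $\|Y\|\le2\|h^{\rm s}\|_\infty\|\tilde G\|\lesssim\sqrt B$. From
$$Z(f,h^{\rm s})=[f,GYG]-[f,G]YG-GY[f,G]$$
and (7) we get
$$|Z_{xy}(f,h^{\rm s})|^2\lesssim B\big(\kappa^2|f_x-f_y|^2+\kappa\|[f,G]e_x\|^2+\kappa\|[f,G]e_y\|^2\big).$$
Again the right side does not depend on $h$. By Lemma 5(1) and (10), its sum against $S_{xy}$ is $O(B\kappa)$. This proves (12).

Fix a deterministic $t'$. For $t\le t'$ consider the martingale
$$A_{t'}^{-1/2}\Big(\int_0^{t\wedge\tau}U_{s,t'}\,dM_s^\flat\,U_{s,t'}\Big)A_{t'}^{-1/2}.$$
Its coefficients $Y_e$ are complex symmetric, so its variance rate is $\sup_{\|v\|=1}\sum_e\|Y_ev\|^2$. By (12) and Lemma 5(2), this is $O(\kappa_s\Lambda^2)$. Lemma 4 bounds the martingale by $C\varphi^{3/2}\Lambda$, w.o.p.

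Apply this to a set of $O(\log N)$ times $t'$, chosen so that each $t$ has some $t'\ge t$ with $\kappa_{t'}\le2\kappa_t$. For such a pair,
$$U_{s,t}=U_{t',t}U_{s,t'},\qquad\|U_{t',t}\|\le2,\qquad A_{t'}\le4A_t,$$
and all these matrices commute. So the stochastic integral in (11) has $(t)$-norm $O(\varphi^{3/2}\Lambda)$, simultaneously for all $t\le\tau$. With Step 2,
$$\|R_t^\flat\|_{(t)}\lesssim\varphi^{3/2}\Lambda=o(\epsilon).$$

**Step 4: a pointwise bound on $T$.** By (6),
$$T_t=T_0+\int_0^tT_s^2\,ds+\mathcal N_t,\qquad\mathcal N_t=\int_0^tS(\Xi_s+F_s)\,ds+SM_t.\tag{13}$$
The entry $(SF)_{cb}$ is a sum of two terms of the form $(GVGs_c^2\tilde G)_{bb}$, each $O(\kappa\epsilon\Lambda^2)$ by (7). Next,
$$|(S\Xi)_{cb}|=\Big|\sum_x\tilde G_{xb}(Gs_c^2\tilde Gs_x^2G)_{xb}\Big|\lesssim\epsilon^2\Lambda\sum_x|\tilde G_{xb}|\,\|s_cGe_x\|\lesssim\kappa\epsilon^2\Lambda .$$
The variance rate of $(SM)_{cb}$ is bounded, up to a constant, by two terms of the form
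$$\sum_x|G_{bx}|^2\,\|s_xGs_c^2\tilde Ge_b\|^2\lesssim\kappa\epsilon^4\Lambda^2.$$
Hence, w.o.p.,
$$\|\mathcal N_t\|_{\max}\le\varphi^6\Lambda^3\le B.\tag{14}$$

Let $v_t=T_te_b$. By Step 0, $\|v_t\|_{\ell^1}\lesssim\kappa_t$ and $\|v_t\|\lesssim\Lambda\sqrt{\kappa_t}$. The columns of $\Theta_s$ have Euclidean norm at most $\sqrt{B\kappa_s}$. So (9) gives
$$\|T_sv_s\|\le\|\Theta_sv_s\|+\|T_s-\Theta_s\|\,\|v_s\|\lesssim(\sqrt B+\epsilon\Lambda)\kappa_s^{3/2}\lesssim\sqrt B\,\kappa_s^{3/2}.$$
Take the inner product of the $b$-th column of (13) with $v_t$. This gives
$$\|v_t\|^2\lesssim B\kappa_t+\sqrt{B\kappa_t}\,\|v_t\|.$$
The same argument applies to rows, so
$$\|T_te_b\|+\|e_b^TT_t\|\lesssim\sqrt{B\kappa_t}.\tag{15}$$
Inserting (15) into (13) yields $\|T_t\|_{\max}\lesssim\varphi B$. For the pairs $(z,\bar z)$ and $(w,\bar w)$ this says
$$\|s_aGe_b\|^2+\|s_a\tilde Ge_b\|^2\lesssim\varphi B.\tag{16}$$

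**Step 5: improving (A).** Take a deterministic time grid of mesh $N^{-30}$. W.o.p. $G_t$ varies by $O(N^{-8})$ between consecutive grid points. It therefore suffices to show $\|G_t-m\|_{\max}=o(\Lambda)$ at grid times $t\le\tau$.

W.o.p., at all grid times, $|H_{aa}|\lesssim\varphi\sqrt B$ and (4) holds for $v=G^{(a)}e_b$ and $Q=G^{(a)}$. These events do not involve $\tau$. For $t\le\tau$ we have $|G_{aa}|\asymp1$, so (3) and (16) give
$$\|s_aG^{(a)}e_b\|+\|s_aG^{(a)}s_a\|_{\rm HS}\lesssim\sqrt{\varphi B},\qquad\operatorname{Tr}s_aG^{(a)}s_a=\sum_xS_{ax}G_{xx}+O(\varphi B).$$
Hence $|G_{ab}|\lesssim\varphi^{3/2}\sqrt B$ for $a\ne b$. With $y_a=G_{aa}-m$, we also get
$$\frac1{G_{aa}}=\frac1m-t(Sy)_a+O(\varphi^{5/2}\sqrt B).$$
Since $|y_a|^2\le\Lambda^2\le\sqrt B$, this gives $\|(1-tm^2S)y\|_\infty\lesssim\varphi^{5/2}\sqrt B$. By Lemma 3, $\|y\|_\infty\lesssim\varphi^{7/2}\sqrt B=o(\Lambda)$.

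All three conditions are thus strict at $\tau$. Hence $\tau=1$, and (7)–(16) hold on $[0,1]$, w.o.p. ∎

## 4. A two-resolvent trace

**Proposition 7.** *For any $z,w\in\mathbb D$, w.o.p.,*
$$\sum_{a,b}S_{ab}G_{ab}(z)G_{ab}(w)=\operatorname{Tr}\frac{m(z)m(w)S}{1-m(z)m(w)S}+O(\varphi^7N\Lambda^3).$$

*Proof. Opposite half-planes.* We must bound $\operatorname{Tr}(T_1-\Theta_1)$. By (13),
$$T_t-\Theta_t=\int_0^t(T_s^2-\Theta_s^2)\,ds+\mathcal N_t.\tag{17}$$
By (15), $\|T_s\|_{\rm HS}+\|\Theta_s\|_{\rm HS}\lesssim\sqrt{NB\kappa_s}$. With (9), this gives
$$\|T_s^2-\Theta_s^2\|_{\rm HS}\lesssim\epsilon\sqrt{NB}\,\kappa_s^{3/2}.$$
Multiply (17) by $T_t+\Theta_t$ and take the trace. The absolute values of the entries of $T_t+\Theta_t$ sum to $O(N\kappa_t)$. So, by (14),
$$|\operatorname{Tr}(T_t^2-\Theta_t^2)|\lesssim\epsilon NB\kappa_t+N\kappa_t\varphi^6\Lambda^3\lesssim\varphi^6N\Lambda^3\kappa_t.$$
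Now take the trace of (17) at $t=1$.

*Same half-plane.* We work at $t=1$, where (A), (B) and (7) hold for both resolvents. Let $L=G\circ\tilde G$ and $Q=G^{(a)}s_c^2\tilde G^{(a)}$. By (3),
$$(LS)_{ac}=G_{aa}\tilde G_{aa}\,(S_{ac}+\xi^TQ\xi).$$
The matrix $s_aGs_c$ has operator norm at most $\epsilon^2$ and Hilbert–Schmidt norm $O(\Lambda)$. By (3) and (7), it differs from $s_aG^{(a)}s_c$ by $O(\Lambda^2)$ in Hilbert–Schmidt norm. Hence
$$\|s_aQs_a\|_{\rm HS}\lesssim\epsilon^2\Lambda,\qquad \operatorname{Tr}s_aQs_a=(SLS)_{ac}+O(\Lambda^3).$$
By (4) and (A), we get $(1-m\tilde mS)LS=m\tilde mS+O(\varphi^6\Lambda^3)$ entrywise. Apply Lemma 3 and take the trace. ∎

## 5. Proof of Theorem 1

Fix $z\in\mathbb D$ and put $\Delta=G(z)-m$. Let $\partial_{ax}$ be the derivative with respect to $H$ in the direction $e_ae_x^T+e_xe_a^T$. Then
$$\mathbb E[H_{ax}\Psi]=S_{ax}\mathbb E\,\partial_{ax}\Psi,\qquad\partial_{ax}G_{cd}=-G_{ca}G_{xd}-G_{cx}G_{ad}.$$
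From $\Delta=-m(HG+mG)$ we obtain the loop equation
$$\mathbb E[\Delta_{ab}\Psi]=m\sum_xS_{ax}\,\mathbb E\big[(\Delta_{xx}G_{ab}+G_{ax}G_{xb})\Psi-G_{xb}\,\partial_{ax}\Psi\big].\tag{18}$$

The error terms in (18) must be estimated through their covariance with the observable, since their absolute size is too large when $N$ is large. The next lemma does this.

**Lemma 8.** *Let $\Phi$ be a $C^1$ Lipschitz function of $H$ with $\mathbb E\Phi=0$. Put $\mathsf a^2=\max_a\sum_xS_{ax}\mathbb E|\partial_{ax}\Phi|^2$. Then, for all indices,*
$$|\mathbb E\,\Phi\Delta_{ab}|\lesssim\varphi^5\mathsf a\Lambda,\qquad|\mathbb E\,\Phi\Delta_{ab}\Delta_{cd}|\lesssim\varphi^{11}\mathsf a\Lambda^2.$$

*Proof.* A monomial $\Pi=\prod_{j=1}^k\Delta_{a_jb_j}$ has degree $k$ and $2k$ index slots. If these slots carry $n$ distinct values, put
$$\operatorname{wt}\Pi=(\varphi^6\Lambda)^k\varphi^{-2n}\ge(\varphi^2\Lambda)^k,\qquad\langle\Pi\rangle=\mathbb E\,\Phi\Pi .$$
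Let $k_*=\lceil\log N\rceil$. Let $\mathsf c$ be the maximum of $|\langle\Pi\rangle|/\operatorname{wt}\Pi$ over all monomials with $1\le k\le k_*$. It suffices to show that $\mathsf c\lesssim\varphi\mathsf a$.

By (A) and the deterministic bound $\|\Delta\|_{\max}\le2N$, we have $\mathbb E\|\Delta\|_{\max}^p\le2\Lambda^p$ for $p\le2k_*+2$. The Gaussian Poincaré inequality gives $\mathbb E|\Phi|^2\le N\mathsf a^2$. So in degree $k_*+1$,
$$|\langle\Pi\rangle|\le2\sqrt N\,\mathsf a\,\Lambda^{k_*+1}\le\mathsf a\operatorname{wt}\Pi.$$
In degree zero, $\langle1\rangle=0$.

Now let $\Pi=\Delta_{ab}\Pi'$ have degree $k\le k_*$, and apply (18) with $\Psi=\Phi\Pi'$. By Cauchy–Schwarz, the term in which $\Phi$ is differentiated is $O(\mathsf a\Lambda^k)$. The remaining terms are
$$m\sum_xS_{ax}\Big\langle(\Delta_{xx}G_{ab}+G_{ax}G_{xb})\Pi'+\sum_{j\ge2}G_{xb}(G_{a_ja}G_{xb_j}+G_{a_jx}G_{ab_j})\Pi'_j\Big\rangle,$$
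where $\Pi'_j$ is $\Pi'$ with the factor $\Delta_{a_jb_j}$ omitted. Substitute $G=m+\Delta$. This produces $O(k)$ terms, of three kinds.

1. *No Kronecker delta.* The degree is $k+1$ and no index value is lost. The weight is at most $\varphi^6\Lambda\operatorname{wt}\Pi\le\varphi^{-10}\operatorname{wt}\Pi$.
2. *A delta involving $x$.* The sum over $x$ collapses and gives a factor at most $2B$. The degree lies between $k-2$ and $k$, and at most four index values are lost. So the factor times the weight is at most $2B(\varphi^6\Lambda)^{-2}\varphi^8\operatorname{wt}\Pi=2\varphi^{-12}\operatorname{wt}\Pi$.
3. *A single delta, not involving $x$.* For each slot $p$ other than the first that carries the value $a$, we get $m^2\sum_xS_{ax}\langle\Pi^{p,x}\rangle$. Here $\Pi^{p,x}$ is $\Pi$ with $x$ placed in the first slot and in slot $p$.

Put $\mathsf b=\mathsf a+k_*\varphi^{-2}\mathsf c$. We have shown
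$$\langle\Pi\rangle=m^2\sum_p\sum_xS_{ax}\langle\Pi^{p,x}\rangle+O(\mathsf b\operatorname{wt}\Pi).\tag{19}$$
We distinguish cases by the number of occurrences of $a$ in $\Pi$.

*If $a$ occurs once,* the sum in (19) is empty.

*If $a$ occurs at least three times,* then $\Pi^{p,x}$ retains all the old values. Its weight is $\varphi^{-2}\operatorname{wt}\Pi$ when $x$ is a new value, and $\operatorname{wt}\Pi$ otherwise. The old values have total $S_{a\cdot}$-mass at most $4k_*B\le\varphi^{-2}$. So the sum is $O(\mathsf b\operatorname{wt}\Pi)$.

*If $a$ occurs exactly twice,* there is a single $p$. Put $\chi(y)=\langle\Pi^{p,y}\rangle$, and let $I$ be the set of values in the other slots, so $a\notin I$ and $|I|\le2k_*$. For $y\notin I$, (19) applied to $\Pi^{p,y}$ gives
$$|((1-m^2S)\chi)(y)|\lesssim\mathsf b\operatorname{wt}\Pi.$$
For $y\in I$, the same quantity is at most $2\varphi^2\mathsf c\operatorname{wt}\Pi$, by the definition of $\mathsf c$. By Lemma 3 and (2), the matrix
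$$(1-m^2S)^{-1}=1+m^2(1-m^2S)^{-1}S$$
has absolute row sums $O(\varphi)$ and off-diagonal entries $O(\varphi B)$. Therefore
$$|\langle\Pi\rangle|=|\chi(a)|\lesssim(\varphi\mathsf b+k_*\varphi^3B\mathsf c)\operatorname{wt}\Pi\lesssim\varphi\mathsf b\operatorname{wt}\Pi.$$

Combining the cases gives $\mathsf c\lesssim\varphi\mathsf a+(k_*/\varphi)\mathsf c$. Since $k_*/\varphi\to0$, the lemma follows. ∎

Take $\Psi=\Phi$ and $b=a$ in (18), and sum over $a$. Lemma 8 and $|1-m^2|\gtrsim1$ give
$$\mathbb E[\Phi\operatorname{Tr}G(z)]=-\frac m{1-m^2}\sum_{a,x}S_{ax}\,\mathbb E[G_{ax}(z)\,\partial_{ax}\Phi]+O(\varphi^{11}N\mathsf a\Lambda^2).\tag{20}$$
Let $X=\int\operatorname{Tr}G\,d\mu$ and $\Phi=\psi(X)-\mathbb E\psi(X)$. Here either $\psi$ is the identity, or $X$ is real and $\psi\in C^1(\mathbb R)$ has bounded derivative. Then
$$\partial_{ax}\Phi=-2\psi'(X)\int\partial_wG_{ax}(w)\,\mu(dw).$$

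By Harnack's inequality, the disc of radius $\eta/3$ about a point of $\mathbb D$ lies in $\mathbb D(\eta/2,\gamma/2)$. Propositions 6 and 7 apply on this larger domain, since $B(\eta/2)\le2B\le\varphi^{-40}$. Their error bounds also hold in $L^2(\mathbb P)$, because the quantities involved are deterministically bounded by powers of $N$.

Cauchy's formula in $w$ therefore gives $\mathsf a\lesssim\|\psi'\|_\infty\|\mu\|\Lambda/\eta$. It also gives, in $L^2(\mathbb P)$,
$$\frac{2m}{1-m^2}\,\partial_w\sum_{a,x}S_{ax}G_{ax}(z)G_{ax}(w)=\mathcal C(z,w)+O(\varphi^7N\Lambda^3/\eta).$$
Since $\varphi^{11}\Lambda^3=(\log N)^{46}B^{3/2}$, (20) becomes
$$\Big|\operatorname{Cov}(\operatorname{Tr}G(z),\psi(X))-\mathbb E\psi'(X)\int\mathcal C(z,w)\,\mu(dw)\Big|\le\|\psi'\|_\infty\|\mu\|\,\mathcal E.\tag{21}$$

Taking $\psi$ to be the identity and $\mu$ a point mass proves (a). For (b), integrate (21) against $\mu(dz)$. With $Y=(X-\mathbb EX)/\sigma$, this gives
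$$|\mathbb E[Y\psi(Y)-\psi'(Y)]|\le\|\psi'\|_\infty\|\mu\|^2\mathcal E/\sigma^2 .$$
By Stein's lemma [NP, §3.3], the total variation distance from $Y$ to a standard Gaussian is at most the supremum of the left side over $\psi\in C^1$ with $\|\psi'\|_\infty\le2$. This proves (b). Part (c) was proved in Proposition 6. ∎

## 6. Band matrices

Constants may now depend on $u$, $d$ and $E$.

### 6.1 Deterministic estimates

Let $W$ be large. Monotonicity of $u$ gives $Z_W\sim W^d$ and $S_{xy}\lesssim W^{-d}$. Hence $\operatorname{Tr}S+\operatorname{Tr}S^2\lesssim N/W^d$. The eigenvalues of $S$ are
$$\lambda(p)=Z_W^{-1}\sum_{x\in\mathbb Z^d}u(x/W)\cos(p\cdot x/W),\qquad p\in\tfrac{2\pi W}\ell\mathbb Z^d\cap[-\pi W,\pi W)^d.$$
They have two properties.

- **Small $p$.** As $p\to0$ and $W\to\infty$ jointly, $1-\lambda(p)=(c_u+o(1))|p|^\nu$. For $\nu=2$ this is Taylor's formula; the tails of the second moment are uniformly small by monotonicity. For $\nu<2$, put $y=|p|x/W$. Then $|p|^{-\nu}(1-\lambda(p))$ is a dominated Riemann sum, of mesh $|p|/W$, for $c\int(1-\cos(y\cdot p/|p|))|y|^{-d-\nu}dy$.
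- **Other $p$.** For each $\delta>0$, we have $|\lambda(p)|\le1-c_\delta$ when $|p|\ge\delta$. Indeed, the step distribution dominates a fixed multiple of the uniform distribution on a cube of side $cW$, whose Fourier transform is a product of normalized Dirichlet kernels.

In particular, the spectrum of $S$ lies in $[-1+\gamma,1]$ for some fixed $\gamma>0$.

Write $(1+\eta)\frac S{1+\eta-S}=S+\frac{S^2}{1+\eta-S}$. In the second term, bound the modes $|p|>1$ using $\operatorname{Tr}S^2$. For $1/N\le\eta\le1$ and any $\alpha$, we get
$$B\lesssim\frac1{N\eta}+W^{-d}\Big(1+\int_{|p|\le C}\frac{dp}{\eta+|p|^\nu}\Big)\lesssim(g^{-1}+W^{-d})\log N.\tag{22}$$
The definition of $\Upsilon$ gives $g^{-1}\le\Upsilon^2$ and $W^{-d}\le\Upsilon^2$. So the assumptions of Theorem 2 force $W\to\infty$, and
$$B\lesssim\Upsilon^2\log N\le(\log N)^{-109},\qquad\mathcal E(\eta)\lesssim(\log N)^{52}\,\Upsilon\,\mathcal V(\eta).\tag{23}$$
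Thus Theorem 1 applies near $E$, after decreasing $\gamma$ if necessary.

Now let $\alpha<2$, and note that $\omega^2\mathcal V(\omega)=\max(1,NW^{-d}\omega^\alpha)$. If $z,w\in\mathbb D$ lie in the same half-plane, Lemma 3 gives
$$|\mathcal C(z,w)|\lesssim\operatorname{Tr}S+\operatorname{Tr}S^2\lesssim N/W^d=o(\mathcal V(\eta)).\tag{24}$$
If $z,w\to E$ with $\operatorname{Im}z>0>\operatorname{Im}w$, we claim that
$$\mathcal C(z,w)=\mathcal A(z-w)+o\big(\mathcal V(|z-w|)\big).\tag{25}$$

To prove this, put $\omega=z-w$, $\varrho=\sqrt{4-E^2}$ and $\zeta=m(z)m(w)$. Then $\zeta\to1$, $m'(z)m'(w)\to\varrho^{-2}$, and
$$1-\zeta=\frac{\zeta\omega}{m(z)-m(w)}=-\frac{i\omega}\varrho(1+o(1)).$$
Since $\operatorname{Re}(-i\omega)>0$, we have $|\varrho c_u|p|^\nu-i\omega|\asymp|p|^\nu+|\omega|$. Consequently the absolute values of the terms of $\mathcal A(\omega)$ sum to a quantity $\asymp\mathcal V(|\omega|)$.

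For $|p|\le\delta$, write $1-\zeta\lambda=(1-\zeta)+\zeta(1-\lambda)$. The term of $\mathcal C$ with $p=2\pi Wn/\ell$ then equals the $n$-th term of $\mathcal A$, up to a uniform relative error. That error tends to zero as $N\to\infty$ and then $\delta\to0$.

For $|p|>\delta$, we have $\lambda(1-\zeta\lambda)^{-2}=\lambda+O_\delta(\lambda^2)$ and
$$\sum_{|p|>\delta}\lambda(p)=\operatorname{Tr}S-\sum_{|p|\le\delta}\lambda(p)=O(N/W^d).$$
So these modes contribute $O_\delta(N/W^d)$ to $\mathcal C$. They contribute $O_\delta(N/W^d)$ to $\mathcal A$ as well, because $2\nu>d$. Since $N/W^d=o(\mathcal V(|\omega|))$, (25) follows.

### 6.2 Proof of Theorem 2

Part (a) follows from Theorem 1(a), (23) and (25).

For (b), the variance is the case $w=\bar z$ of (a). Apply Theorem 1(b) to $\operatorname{Re}(e^{i\theta}\operatorname{Tr}G(E+i\eta))$. By (24) and (25), $\sigma^2\sim\frac12\mathcal A(2i\eta)$ for every $\theta$, and $\mathcal E=o(\sigma^2)$ by (23). The Cramér–Wold theorem gives the Gaussian limit.

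For (c), choose an almost analytic extension $\tilde f\in C_c^\infty(\mathbb C)$ of $f$, with $\tilde f(\bar z)=\overline{\tilde f(z)}$ and $|\bar\partial\tilde f|\le C_k|\operatorname{Im}z|^k$ for all $k$. Put
$$\mu_0(dz)=\pi^{-1}\,\bar\partial\big[\tilde f((z-E)/\eta)\big]\,d^2z.$$
The Helffer–Sjöstrand formula gives
$$\operatorname{Tr}f((H-E)/\eta)=\int\operatorname{Tr}G\,d\mu_0,\qquad\|\mu_0\|\lesssim\eta,\qquad\int\frac{d|\mu_0|}{|\operatorname{Im}z|}\lesssim1.$$
Let $\eta'=\eta N^{-c/10}$, and let $\mu$ be the restriction of $\mu_0$ to $|\operatorname{Im}z|\ge\eta'$. The discarded region contributes $O(N^{-D})$ to the last integral, for every $D$. It is therefore deterministically negligible.

Apply Theorem 1 at scale $\eta'$. By (2) and (23), its hypothesis holds and
$$\mathcal E(\eta')\le N^{c/4}\mathcal E(\eta)=o(\mathcal V(\eta)).$$
On the support of $\mu_0\otimes\mu_0$, for $z,w$ in opposite half-planes,
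$$|\mathcal A(z-w)|\lesssim\mathcal V(|z-w|)\lesssim\frac{\eta^2\mathcal V(\eta)}{|\operatorname{Im}z|\,|\operatorname{Im}w|}.$$
So (24) and (25) give
$$\sigma^2=2\iint_{\mathbb C_+\times\mathbb C_-}\mathcal A(z-w)\,\mu_0(dz)\,\mu_0(dw)+o(\eta^2\mathcal V(\eta)).$$
Put $P(t)=\sum_ne^{-tE_c|n|^\nu}$. Then
$$\mathcal A(\omega)=2\int_0^\infty tP(t)e^{it\omega}dt,\qquad\int_{\mathbb C_+}e^{itz}\mu_0(dz)=\frac{\eta e^{itE}}{2\pi i}\hat f(\eta t),$$
where the second identity is Stokes' theorem. The integral of $e^{-itw}$ over $\mathbb C_-$ is its complex conjugate. Hence the main term of $\sigma^2$ is
$$\pi^{-2}\int_0^\infty tP(t/\eta)|\hat f(t)|^2dt.$$
Since $P(t)\asymp1+(E_ct)^{-\alpha}$, this is $\asymp\eta^2\mathcal V(\eta)\ge1$. Therefore $\|\mu\|^2\mathcal E(\eta')=o(\sigma^2)$, and Theorem 1(a),(b) finish the proof. ∎

### 6.3 Free boundary conditions

Let $d=1$ and $N=2n+1$. Up to a scalar factor $1+O(1/W)$, the matrix $H^0$ of [KK] has profile $S^0_{xy}=Z_W^{-1}u((x-y)/W)$ for $|x|,|y|\le n$. We may write $H=H^0+H^1$, where $H^1$ is independent of $H^0$ and has profile $S^1=S-S^0$. Monotonicity of $u$ gives
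$$\sum_x\max_yS^1_{xy}\le1,\qquad\sum_{x,y}S^1_{xy}\lesssim WI,\qquad I:=1+\int\min(|t|,N/W)\,u(t)\,dt.$$
Let $G^0$ be the resolvent of $H^0$. Then $\|G^2-(G^0)^2\|_{\rm HS}\le2\eta^{-3}\|H^1\|_{\rm HS}$. The Poincaré inequality gives
$$\operatorname{Var}(\operatorname{Tr}G-\operatorname{Tr}G^0)\lesssim W^{-1}\eta^{-6}\sum_{x,y} S^1_{xy}+\eta^{-4}\sum_x\max_yS^1_{xy}\lesssim\eta^{-6}I.$$
Our resolvent asymptotics therefore transfer to $H^0$ in the following cases.

- For fixed nonreal $z,w$ and $(\log N)^{101}\le W\ll N$, since $I=o(N/W)$. This contains the range of (1).
- In Theorem 2(b), when $\nu>1$ and $\eta\ge(W/N)^{1/5}$, since then $I=O(1)$.
- In Theorem 2(b) on its whole range of $\eta$, when $u$ has compact support and $N\ge W^4$. Here $H^1$ has rank $O(W)$, so $|\operatorname{Tr}G-\operatorname{Tr}G^0|\lesssim W/\eta=o(\sqrt{\mathcal V(\eta)})$.
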